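\documentclass[11pt,twoside]{amsart}
\usepackage{amssymb,amsthm,amsmath,hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\GL}{\textup{GL}}
\newcommand{\Aut}{\textup{Aut}}
\newcommand{\Out}{\textup{Out}}
\newcommand{\tr}{\textup{tr}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{theorem*}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\begin{document}

\title[Groups in which almost all $M^{th}$ powers are trivial]{Groups of unbounded exponent in which almost all $M^{th}$ powers are trivial}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $M$ be divisible by the cube of a prime $p$, for instance $M=8$. We show that the proportion of solutions of $x^M=1$ in a finite group can be arbitrarily close to $1$ while the exponent of the group is arbitrarily large. For every $k\geq 2$ we construct (i) an infinite $k$-generator virtually abelian group in which $x^{p^3}=1$ for all $x$ outside a subgroup of index $p^k$, (ii) a group containing any given solvable group of derived length $\ell$, in which $x^{p^{\ell+2}}=1$ outside a subgroup of index $p^k$, and (iii) irreducible subgroups of $\GL(n,q)$ of exponent $p^3$ in which the proportion of elements with eigenvalue $1$ is at most $p^{-k}$. Thus the solution of the restricted Burnside problem does not extend to groups which satisfy the Burnside law with probability close to $1$. As an application, the quotient of $\Out(F_n)$ by the eighth powers of the transvections is infinite for every $n\geq 3$.
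\end{abstract}

\maketitle

%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction}

A basic aim of statistical group theory is to read the structure of a finite group from the distribution of a simple function on it. The power map $\omega_M\colon G\rightarrow G$, $x\mapsto x^M$, is the first such function to consider. For $G=\GL(n,q)$, Kundu and Singh~\cite{KuS} obtained generating functions which enumerate its image. Here we let $G$ be an arbitrary finite group and study the opposite extreme, where $\omega_M$ is almost constant. Write $P(G,M)$ for the proportion of elements of $G$ which satisfy $x^M=1$. If $P(G,M)=1$, then Zelmanov's solution of the restricted Burnside problem~\cite{Ze1,Ze2} bounds $|G|$ in terms of $M$ and the number of generators. The central question is how much of this survives when $P(G,M)$ is merely close to $1$. We prove that even the exponent escapes all control.

\begin{theorem*}
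Let $M$ be divisible by the cube of a prime, and let $\varepsilon>0$. There is an integer $k$ such that, for every $m\geq 1$, some finite $k$-generator group $G$ has an element of order $m$ and satisfies $P(G,M)>1-\varepsilon$.
\end{theorem*}

\noindent For example, there is a single infinite group on $7$ generators in which $x^8=1$ holds for more than $99$ percent of the elements, and which has finite quotients with this property of order divisible by any given integer. We formulate the problem precisely in Section~\ref{main-problem}. First we recall the work which led to it.

\subsection{Motivation}
It is classical that $P(G,2)>\frac34$ forces $G$ to have exponent at most $2$, and Laffey~\cite{La1} proved the corresponding statement for $M=3$ with the constant $\frac79$. Dixon~\cite{Di} asked whether every word $w$ has such a gap: is there a constant $\eta<1$ such that, in each finite group where $w$ is not a law, the probability of $w=1$ is at most $\eta$? Gaps are known for some commutator words~\cite{DJMN}, and the probabilities of $x^M=1$ and of related laws are compared in~\cite{PV}. In large finite simple groups all fibres of a fixed non-trivial word are small, by Larsen and Shalev~\cite{LS}.

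For power words, the known results point towards a gap. Laffey~\cite{La2,La3} showed that if $M$ is a prime or $M=4$, and $P(G,M)$ is close enough to $1$, then every prime divisor of $|G|$ divides $M$. Mann and Mart\'inez~\cite{MM} used Zelmanov's theorem to prove that, for every $M$, there is a gap among the $k$-generator groups, with a constant depending on $k$. Our theorem shows that the dependence on $k$ cannot be removed. It also shows that neither a bound on the exponent nor a restriction on the prime divisors can replace the gap.

For infinite groups sampled by random walks, laws which hold with limiting probability $1$ without holding identically were found by Amir, Blachar, Gerasimova and Kozma~\cite{ABGK}. Goffer and Greenfeld~\cite{GG} did this for the Burnside law with a large odd exponent, by small cancellation methods. These constructions do not give finite groups.

The closest earlier work comes from a different question. Kov\'acs, Neub\"user and Neumann~\cite{KNN} studied primes which divide the order of a group but are hidden from its generators. To answer a question of theirs, Wall~\cite{Wa} constructed $p$-groups of every rank in which each element outside the Frattini subgroup has a non-trivial central power. See also Scoppola~\cite{Sc}. Malestein and Putman~\cite{MP} constructed such groups in order to answer a question of Farb and Hensel~\cite{FH} on the homology of finite covers of graphs, and applied them to quotients of $\Out(F_n)$. We take two ideas from these papers: the use of $p^{th}$ powers in a truncated algebra, and the passage from a central power to a module without fixed vectors. The exponent of the groups in~\cite{MP} grows with the rank, and to our knowledge the same is true of all earlier examples. The new step here is a construction of exponent $p^3$ in every rank. This is what allows $M$ to stay fixed while the probability tends to $1$.

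\subsection{Organisation of the paper}
Section~\ref{S-prelim} fixes the notation. In Section~\ref{S-matrix} we compute powers in a small group of matrices over a truncated polynomial ring. In Section~\ref{S-prescribed} we take one copy of this group for each affine line of $\F_p^k$, and obtain a $p$-group whose $p^e$-th power map is any prescribed homogeneous function on $\F_p^k$ (Theorem~\ref{T-prescribed}). The infinite groups are constructed in Theorem~\ref{T-infinite}. The theorem stated above is Corollary~\ref{C-finite}, and the subgroups of $\GL(n,q)$ are in Corollary~\ref{C-GL}. In Theorem~\ref{T-solvable} we show that any solvable group can be placed inside the small exceptional set. Proposition~\ref{P-sharp} shows that, among solvable overgroups, the value of $M$ used there is optimal up to a factor $p^2$. The applications to free groups are in Theorem~\ref{T-primitive}.

Our main theorem does not cover cube-free $M$, and we prove nothing about prime exponents. We comment on this at the end of Section~\ref{S-cube}.

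%%%%%%%%%%%%%%%%%%%%%%%%
\section{The power map in semidirect products}\label{S-prelim}

Throughout, $p$ is a prime, $k$ is a positive integer and $V=\F_p^k$, written additively. All actions are on the left. If $N$ is a module for a group $E$, then in $N\rtimes E$ we have
\begin{equation}\label{E-norm}
(v,x)^M=\bigl((1+x+\cdots+x^{M-1})v,\ x^M\bigr).
\end{equation}

For groups $A$ and $T$, let $A^T$ be the group of all functions $T\rightarrow A$. The group $T$ acts on it by $(x\psi)(g)=\psi(gx)$. We shall use the Kaloujnine--Krasner theorem: if $A$ is a normal subgroup of $S$ and $S/A\cong T$, then $S$ embeds in $A^T\rtimes T$.

\subsection{The main problem}\label{main-problem}
Fix $M$, and suppose that $P(G,M)$ is larger than a constant $\eta<1$ which depends only on $M$. Dixon's question asks whether $\eta$ can be chosen so that the exponent of $G$ must divide $M$. We consider the weaker demand that the exponent of $G$, or just its set of prime divisors, be bounded in terms of $M$. Our counterexamples have the following form.

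\begin{definition}
An {\bf $(M,k)$-group} is a group $G$ together with a surjective homomorphism $\pi\colon G\rightarrow V$ such that $x^M=1$ whenever $\pi(x)\neq 0$. We call $\ker\pi$ the {\bf kernel} of $G$.
\end{definition}

\noindent A finite $(M,k)$-group satisfies $P(G,M)\geq 1-p^{-k}$. The property passes to subgroups which map onto $V$, and to quotients by normal subgroups contained in the kernel. It also passes from $M$ to any multiple of $M$. Our aim is to find $(M,k)$-groups with complicated kernels, where $k$ is arbitrary and \emph{$M$ does not depend on $k$}.

%%%%%%%%%%%%%%%%%%%%%%%%
\section{Powers in a subgroup of $\GL(p,R)$}\label{S-matrix}

Fix an integer $e\geq 2$. Put $s=p^{e-1}$ and $R=\F_p[t]/(t^{s+1})$. Let $\gamma$ be the $p\times p$ permutation matrix of a $p$-cycle. If $D$ is a diagonal $p\times p$ matrix over $\F_p$ and $c\not\equiv 0\pmod p$, then the matrices $\gamma^{cj}D\gamma^{-cj}$, $0\leq j<p$, are the $p$ cyclic shifts of $D$. Hence
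\begin{equation}\label{E-shift}
(D\gamma)^p=\det(D)\,I,\qquad \sum_{j=0}^{p-1}\gamma^{cj}D\gamma^{-cj}=\tr(D)\,I.
\end{equation}
Define
$$B_0=\{y\in\GL(p,R)\mid y\equiv I+tD\gamma \pmod{t^2}\text{ for a diagonal matrix $D$ over }\F_p\},$$
and write $D(y)$ for the matrix $D$. Then $B_0$ is a finite $p$-group, and $y\mapsto D(y)$ is a homomorphism onto the additive group of diagonal matrices. The matrix $\gamma$ normalises $B_0$, with $D(\gamma y\gamma^{-1})=\gamma D(y)\gamma^{-1}$. So $B=B_0\rtimes\langle\gamma\rangle$ is a $p$-subgroup of $\GL(p,R)$. The maps
$$\alpha(y\gamma^c)=c,\qquad \beta(y\gamma^c)=\tr\,D(y)\qquad (y\in B_0,\ c\in\F_p)$$
are homomorphisms $B\rightarrow\F_p$, and $(\alpha,\beta)\colon B\rightarrow\F_p^2$ is surjective. Let $\zeta=(1+t^s)I$. This is a central element of $B$ of order $p$. Since $s\geq 2$, we have $\alpha(\zeta)=\beta(\zeta)=0$.

\begin{lemma}\label{L-block}
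Let $b\in B$.
\begin{enumerate}
\item If $\alpha(b)=0$, then $b^s=\zeta^{\det D(b)}$. In particular $b^s\in\langle\zeta\rangle$ and $b^{ps}=1$.
\item If $\alpha(b)\neq 0$, then $b^{ps}=\zeta^{\beta(b)}$.
\end{enumerate}
\end{lemma}
\begin{proof}
In the first case $b\in B_0$. Put $D=D(b)$. Since $s$ is a power of the characteristic and $t^{s+1}=0$, Equation~\eqref{E-shift} gives
$$b^s=I+(b-I)^s=I+t^s(D\gamma)^s=I+t^s\det(D)^{s/p}I.$$
As $\det(D)\in\F_p$, the right hand side is $\zeta^{\det D}$.

In the second case write $b=y\gamma^c$ with $y\in B_0$ and $c\neq 0$. Then $b^p=\prod_{j=0}^{p-1}\gamma^{cj}y\gamma^{-cj}$ lies in $B_0$, and $D(b^p)=\beta(b)I$ by Equation~\eqref{E-shift}. This matrix has determinant $\beta(b)^p=\beta(b)$. Now apply (1) to $b^p$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%
\section{Prescribed $M^{th}$ powers when $M$ is a prime power}\label{S-prescribed}

A function $f\colon V\rightarrow\F_p$ is called {\bf homogeneous} if $f(ja)=jf(a)$ for all $j\in\F_p$ and $a\in V$. Thus $f$ is linear on each line through $0$, and its restrictions to different lines are unrelated. A power map commutes with taking powers, so homogeneity is necessary in the next theorem. It turns out to be the only constraint.

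\begin{theorem}\label{T-prescribed}
Let $e\geq 2$, and let $f\colon V\rightarrow\F_p$ be homogeneous. There are a finite $p$-group $H$, a surjective homomorphism $\pi\colon H\rightarrow V$ and a central element $z\in\ker\pi$ of order $p$ such that
$$x^{p^e}=z^{f(\pi(x))}\qquad\text{for all }x\in H.$$
\end{theorem}
\begin{proof}
For each one-dimensional subspace $L$ of $V$, choose linear forms $\lambda_L$ and $\mu_L$ on $V$ such that $\lambda_L$ is non-zero on $L$ and $\mu_L$ agrees with $f$ on $L$. Let $X_L=V/L$ be the set of affine lines with direction $L$, and let $X$ be the disjoint union of the sets $X_L$. The group $V$ acts on each $X_L$ by translation. Let $B$ be the group of Section~\ref{S-matrix}, and form the wreath product $B^X\rtimes V$, with multiplication
$$(b,a)(b',a')=\bigl((b_\xi\, b'_{\xi-a})_{\xi\in X},\ a+a'\bigr).$$
Let $\widetilde H$ consist of the pairs $(b,a)$ such that, for every $L$,
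\begin{equation}\label{E-tie}
\alpha(b_\xi)=\lambda_L(a)\ \text{ for all }\xi\in X_L,\qquad\text{and}\qquad \sum_{\xi\in X_L}\beta(b_\xi)=\mu_L(a).
\end{equation}
These conditions are additive and are unchanged by translating the indices, so $\widetilde H$ is a subgroup. It maps onto $V$, because $(\alpha,\beta)$ is surjective.

The subgroup $Z=\langle\zeta\rangle^X$ is contained in $\widetilde H$. As $\zeta$ is central in $B$, conjugation by $(b,a)$ acts on $Z$ by translating the indices by $a$. Therefore the homomorphism
$$\sigma\colon Z\rightarrow\F_p,\qquad (\zeta^{n_\xi})_{\xi\in X}\mapsto\sum_{\xi\in X}n_\xi$$
is invariant under conjugation. Put $H=\widetilde H/\ker\sigma$, and let $\pi\colon H\rightarrow V$ be the induced map. Let $z$ be the image in $H$ of any element of $Z$ on which $\sigma$ takes the value $1$. Then $z$ is central of order $p$, and $\pi(z)=0$.

It remains to show, for $x=(b,a)\in\widetilde H$, that $x^{p^e}\in Z$ and $\sigma(x^{p^e})=f(a)$. If $a=0$, then $\alpha(b_\xi)=0$ for all $\xi$, so $x^{p^e}=1$ by Lemma~\ref{L-block}(1). This agrees with $f(0)=0$.

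Now let $a\neq 0$. We have $x^p=(b',0)$, where
$$b'_\xi=b_\xi\, b_{\xi-a}\cdots b_{\xi-(p-1)a}.$$
For $\xi\in X_L$, Equation~\eqref{E-tie} gives $\alpha(b'_\xi)=p\lambda_L(a)=0$. By Lemma~\ref{L-block}(1),
$$x^{p^e}=(x^p)^s=(\zeta^{n_\xi})_{\xi\in X}\in Z,\qquad\text{where }\zeta^{n_\xi}=(b'_\xi)^s.$$
We add up the $n_\xi$ one direction at a time.

\textbf{Case 1:} Suppose $a\notin L$. Since $x$ commutes with $x^{p^e}$, we have $n_{\xi+a}=n_\xi$ for all $\xi$. All orbits of translation by $a$ on $X_L$ have length $p$. Hence $\sum_{\xi\in X_L}n_\xi=0$ in $\F_p$.

\textbf{Case 2:} Suppose $L=\langle a\rangle$. Translation by $a$ fixes each $\xi\in X_L$, so $b'_\xi=b_\xi^p$. Also $\alpha(b_\xi)=\lambda_L(a)\neq 0$. By Lemma~\ref{L-block}(2), $n_\xi=\beta(b_\xi)$. Hence, by Equation~\eqref{E-tie},
$$\sum_{\xi\in X_L}n_\xi=\mu_L(a)=f(a).$$
Together the two cases give $\sigma(x^{p^e})=f(a)$.
\end{proof}

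\noindent In particular $P(H,p^e)=|f^{-1}(0)|/p^k$, where $f^{-1}(0)\setminus\{0\}$ can be any union of punctured lines. For our purpose the useful choice is the one which makes $x^{p^e}$ \emph{non-trivial} as often as possible.

\begin{corollary}\label{C-secret}
For all $e\geq 2$ and $k\geq 1$ there are a finite $p$-group $H_e$ of exponent $p^{e+1}$, a surjective homomorphism $\pi\colon H_e\rightarrow V$ and a central element $z\in\ker\pi$ of order $p$, such that $x^{p^e}$ generates $\langle z\rangle$ whenever $\pi(x)\neq 0$.
\end{corollary}
\begin{proof}
Apply Theorem~\ref{T-prescribed}, with $f(0)=0$ and with $f(a)$ equal to the first non-zero coordinate of $a$ for $a\neq 0$.
\end{proof}

\begin{example}
Let $p=e=2$, so that $|B_0|=2^6$. There are $d=2^k-1$ directions and $|X|=2^{k-1}d$ affine lines. Counting the conditions~\eqref{E-tie} gives $|H_2|=2^{5|X|-d+k+1}$. The order grows quickly with $k$, but the exponent does not change.
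\begin{center}
\begin{tabular}{|c|c|c|c|}\hline
$k$ & $|H_2|$ & Exponent & Proportion of $x$ with $x^4=z$\\ \hline
$2$ & $2^{30}$ & $8$ & $3/4$\\
$3$ & $2^{137}$ & $8$ & $7/8$\\
$4$ & $2^{590}$ & $8$ & $15/16$\\ \hline
\end{tabular}
\end{center}
\end{example}

%%%%%%%%%%%%%%%%%%%%%%%%
\section{Almost trivial $M^{th}$ powers when $M$ is divisible by a cube}\label{S-cube}

We now let the central element $z$ act on a module.

\begin{lemma}\label{L-module}
Let $E$ be a group with a surjective homomorphism $\pi\colon E\rightarrow V$ and a central element $z$ of order $p$. Suppose that $x^{M}$ generates $\langle z\rangle$ whenever $\pi(x)\neq 0$. Let $N$ be an $E$-module annihilated by $1+z+\cdots+z^{p-1}$.
\begin{enumerate}
\item The group $N\rtimes E$ is a $(pM,k)$-group, with respect to $(v,x)\mapsto\pi(x)$.
\item If $N$ has no element of order $p$, then an element $x$ with $\pi(x)\neq 0$ fixes no non-zero element of $N$.
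\end{enumerate}
\end{lemma}
\begin{proof}
Let $\pi(x)\neq 0$. Then $x^{pM}=1$, and in the group ring
$$\sum_{i=0}^{pM-1}x^i=\Bigl(\sum_{i=0}^{M-1}x^i\Bigr)(1+z+\cdots+z^{p-1}).$$
So (1) follows from Equation~\eqref{E-norm}. If $x$ fixes $v$, then so does $z\in\langle x\rangle$, and hence $pv=0$. This proves (2).
\end{proof}

For $E$ and $z$ as in the lemma, and any abelian group $A$, put
$$N(E,A)=\Bigl\{\phi\in A^E\ \Big|\ \sum_{j=0}^{p-1}\phi(gz^j)=0\text{ for all }g\in E\Bigr\}.$$
Since $z$ is central, this is a submodule of $A^E$. It is annihilated by $1+z+\cdots+z^{p-1}$.

\begin{theorem}\label{T-infinite}
For every prime $p$ and every $k\geq 2$, there is a $(p^3,k)$-group $\Gamma$ which is generated by $k$ elements and has a non-trivial free abelian normal subgroup $\Lambda$ of finite index, contained in its kernel.
\end{theorem}
\begin{proof}
Let $H=H_2$ be the group of Corollary~\ref{C-secret}, and let $N=N(H,\Z)$. This is a free abelian group of rank $(p-1)|H|/p>0$. By Lemma~\ref{L-module}, $N\rtimes H$ is a $(p^3,k)$-group. Choose $h_1,\ldots,h_k\in H$ which map to a basis of $V$, and choose $0\neq v\in N$. Put
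\begin{equation}\label{E-generators}
g_2=(v,h_2),\qquad g_i=(0,h_i)\ \text{ for }i\neq 2,\qquad \Gamma=\langle g_1,\ldots,g_k\rangle.
\end{equation}
Then $\Gamma$ maps onto $V$, so it is a $(p^3,k)$-group.

We claim that $\langle g_1,g_2\rangle$ is infinite. The group $N\rtimes H$ acts on $N\otimes\Q$ by the affine maps $(v',h)u=v'+hu$. If $\langle g_1,g_2\rangle$ were finite, it would fix the barycentre $u$ of one of its orbits. Then $h_1u=u$, so $u=0$ by Lemma~\ref{L-module}(2) applied to $N\otimes\Q$. But $g_2$ sends $0$ to $v\neq 0$. This proves the claim.

The subgroup $\Lambda=\Gamma\cap N$ is free abelian, normal of finite index in $\Gamma$, and contained in the kernel. It is non-trivial because $\Gamma$ is infinite.
\end{proof}

\begin{corollary}\label{C-finite}
Let $p^3\mid M$ and $k\geq 2$. For every $m\geq 1$ there is a finite solvable $k$-generator group $G$ which has an element of order $m$ and satisfies
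$$P(G,M)\geq 1-p^{-k}.$$
\end{corollary}
\begin{proof}
Take $G=\Gamma/m\Lambda$. It is a $(p^3,k)$-group, and it is an extension of $\Lambda/m\Lambda\cong(\Z/m\Z)^r$, with $r\geq 1$, by a finite $p$-group.
\end{proof}

\noindent Choosing $k$ with $p^{-k}<\varepsilon$ gives the theorem stated in the introduction. The numerical example given there is the case $p=2$, $k=7$.

The same phenomenon occurs over any finite field of characteristic other than $p$.

\begin{corollary}\label{C-GL}
Let $q$ be a prime power with $(q,p)=1$, and let $k\geq 1$. For some $n$ there is an irreducible subgroup $J\leq\GL(n,q)$ of exponent $p^3$, in which the proportion of elements having eigenvalue $1$ is at most $p^{-k}$. The affine group $\F_q^n\rtimes J$ satisfies $P(\F_q^n\rtimes J,\,p^3)\geq 1-p^{-k}$.
\end{corollary}
\begin{proof}
By Maschke's theorem, $H_2$ has an irreducible module $N=\F_q^n$ on which $z$ acts non-trivially. The fixed space of $z$ is a proper submodule, so it is zero. Thus $z-1$ is invertible on $N$, and $1+z+\cdots+z^{p-1}$ annihilates $N$. Let $J$ be the image of $H_2$ in $\GL(n,q)$. Its exponent is $p^3$, because $z$ is a $p^2$-th power with non-trivial image. The fibres of $H_2\rightarrow J$ all have the same size, so the remaining assertions follow from Lemma~\ref{L-module}.
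\end{proof}

By Laffey's theorems~\cite{La2,La3}, the conclusion of the theorem in the introduction is false when $M$ is a prime and when $M=4$. Among the powers of $2$, it therefore holds exactly for $M\geq 8$. We do not know whether it holds for any cube-free $M$.

%%%%%%%%%%%%%%%%%%%%%%%%
\section{Solvable subgroups of $(M,k)$-groups}

The kernels obtained so far are virtually abelian. We now show that the construction can be repeated, and that each repetition costs only one more factor $p$ in $M$.

\begin{proposition}\label{P-extension}
Let $G_1$ be an $(M,k)$-group and let $T$ be a subgroup of its kernel. Let $S$ be a group with a normal subgroup $A$ such that $S/A\cong T$.
\begin{enumerate}
\item If $A$ is abelian and $p^2\mid M$, then $S$ embeds in the kernel of a $(pM,k)$-group $G$.
\item If the exponent of $A$ divides $m$, then $S$ embeds in the kernel of an $(mM,k)$-group $G$.
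\end{enumerate}
In both cases $G$ is finite if $G_1$ and $A$ are finite, and is solvable if $G_1$ and $A$ are solvable.
\end{proposition}
\begin{proof}
By the Kaloujnine--Krasner theorem, it is enough to embed $A^T\rtimes T$.

(1) Write $M=p^em'$ with $e\geq 2$ and $p\nmid m'$. Form the fibre product
$$E=\{(g,h)\in G_1\times H_e\mid \pi(g)=\pi(h)\},$$
which maps onto $V$. Identify $z$ with $(1,z)\in E$, and $T$ with $T\times 1\leq E$. Then $z$ is central and $T\cap\langle z\rangle=1$. If $x=(g,h)$ has non-zero image in $V$, then $x^M=(1,(h^{p^e})^{m'})$ generates $\langle z\rangle$. By Lemma~\ref{L-module}, $G=N(E,A)\rtimes E$ is a $(pM,k)$-group.

For $\psi\in A^T$, define $\phi\in A^E$ by
$$\phi(\tau)=\psi(\tau),\qquad \phi(\tau z)=-\psi(\tau)\qquad(\tau\in T),$$
and $\phi=0$ outside $T\cup Tz$. Then $\phi\in N(E,A)$, and $\psi\mapsto\phi$ is an injective $T$-equivariant homomorphism. So $A^T\rtimes T$ embeds in $N(E,A)\rtimes T$, which lies in the kernel of $G$.

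(2) Take $G=A^{G_1}\rtimes G_1$. If $x\in G$ has non-zero image in $V$, then $x^M\in A^{G_1}$, so $x^{mM}=1$. Extending functions by the identity outside $T$ embeds $A^T\rtimes T$ in the kernel of $G$.

The last assertion is clear from the two constructions.
\end{proof}

\begin{theorem}\label{T-solvable}
Let $S$ be a group with a finite series of normal subgroups, in which $\ell$ of the factors are abelian and the others have finite exponents $m_1,\ldots,m_r$. Put $M=p^{\ell+2}m_1\cdots m_r$. Then, for every $k\geq 1$, the group $S$ embeds in the kernel of an $(M,k)$-group $G$. We may take $G$ to be finite if $S$ is finite, and solvable if $S$ is solvable.

In particular, every finite solvable group of derived length $\ell$ is a subgroup of a finite solvable group $G$ with
$$P(G,p^{\ell+2})\geq 1-p^{-k}.$$
\end{theorem}
\begin{proof}
Let $S=S_0\geq S_1\geq\cdots\geq S_{\ell+r}=1$ be the series. The trivial group $S/S_0$ is the kernel of the $(p^2,k)$-group $V$. To pass from $S/S_i$ to $S/S_{i+1}$, apply Proposition~\ref{P-extension} with $A=S_i/S_{i+1}$. This multiplies $M$ by $p$ for an abelian factor, and by $m_j$ for a factor of exponent $m_j$.
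\end{proof}

\begin{example}
Let $p=2$. Every metabelian group lies in a group in which $x^{16}=1$ outside a subgroup of index $2^k$. If the metabelian group is finitely generated, the overgroup may be taken finitely generated too, by passing to the subgroup generated by it and by $k$ lifts of a basis of $V$. Taking $\Z\wr\Z$, we obtain such groups of exponential growth.
\end{example}

The number $p^{\ell+2}$ is close to the best possible. To see this we use the following special case of a theorem of Berger~\cite{Be}. If a finite solvable group of order prime to $p$ has an automorphism of order dividing $p^n$ which fixes only the identity, then its Fitting height is at most $n$.

\begin{proposition}\label{P-sharp}
Let $G$ be a finite solvable $(p^n,k)$-group. Then every subgroup $S$ of its kernel with $p\nmid|S|$ has Fitting height at most $n$.
\end{proposition}
\begin{proof}
Let $K$ be the kernel, and let $U$ be a Hall $p'$-subgroup of $K$ containing $S$. By the Frattini argument $G=KN_G(U)$, so some $y\notin K$ normalises $U$. We have $y^{p^n}=1$. If $c\in U$ commutes with $y$, then $cy\notin K$, so $1=(cy)^{p^n}=c^{p^n}$ and $c=1$. By Berger's theorem $U$, and hence $S$, has Fitting height at most $n$.
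\end{proof}

\noindent An iterated wreath product of cyclic groups of $\ell$ distinct prime orders, all different from $p$, has both derived length and Fitting height $\ell$. So the least $n$ for which all finite solvable groups of derived length $\ell$ embed in kernels of finite solvable $(p^n,k)$-groups lies between $\ell$ and $\ell+2$, for every $k$.

%%%%%%%%%%%%%%%%%%%%%%%%
\section{$M^{th}$ powers of primitive elements}

Let $F_n$ be the free group on $x_1,\ldots,x_n$. An element is {\bf primitive} if it belongs to a basis. A {\bf transvection} is an automorphism which sends some $x_i$ to $x_ix_j$ or to $x_jx_i$, with $j\neq i$, and fixes the other generators.

Farb and Hensel~\cite{FH} asked whether the powers of primitive elements span the rational homology of every normal subgroup of finite index. Bridson and Vogtmann~\cite{BV} used infinite Burnside groups to study the quotients of $\Aut(F_n)$ by powers of transvections. Malestein and Putman~\cite{MP} answered the first question negatively, and obtained infinite quotients of the second kind, using exponents which grow with $n$. The case $n=2$ is studied in~\cite{BH}. Theorem~\ref{T-infinite} gives results of both kinds with exponent $8$ for all $n$. The deductions follow the lines of these papers.

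\begin{theorem}\label{T-primitive}
Let $p$ be a prime, let $p^3\mid M$ and let $n\geq 2$.
\begin{enumerate}
\item The quotient of $F_n$ by the $M^{th}$ powers of all primitive elements maps onto an infinite virtually abelian group.
\item There is a normal subgroup $W$ of finite index in $F_n$, with $F_n/W$ of exponent $p^3$, such that the powers of primitive elements which lie in $W$ span a proper subspace of $H_1(W,\Q)$.
\item If $n\geq 3$, the quotient of $\Out(F_n)$ by the normal closure of the $M^{th}$ powers of the transvections is infinite.
\end{enumerate}
\end{theorem}
\begin{proof}
Take $k=n$ in Theorem~\ref{T-infinite}, and define $\rho\colon F_n\rightarrow\Gamma$ by $\rho(x_i)=g_i$, with $g_i$ as in Equation~\eqref{E-generators}. Let $\mathcal R$ be the set of homomorphisms $\theta\colon F_n\rightarrow\Gamma$ for which $\pi\theta$ is surjective. Then $\rho\in\mathcal R$. Each $\theta\in\mathcal R$ maps a basis of $F_n$ to elements whose images form a basis of $V$. Therefore
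\begin{equation}\label{E-primitive}
\theta(u)^{p^3}=1\qquad\text{for all }\theta\in\mathcal R\text{ and all primitive }u.
\end{equation}
Taking $\theta=\rho$ proves (1).

For (2), let $W=\rho^{-1}(\Lambda)$. Then $F_n/W\cong\langle h_1,\ldots,h_n\rangle\leq H_2$, which has exponent $p^3$. The map $\rho$ induces a surjection from $H_1(W,\Q)$ onto $\Lambda\otimes\Q\neq 0$. If $u$ is primitive and $u^j\in W$, then $\rho(u^j)$ is an element of finite order in $\Lambda$, by Equation~\eqref{E-primitive}. So it is trivial, and all these classes lie in the kernel of the surjection.

For (3), note that $\Aut(F_n)$ acts on $\mathcal R$ by precomposition. By Equation~\eqref{E-primitive}, the $M^{th}$ power of a transvection acts trivially. Inner automorphisms preserve each $\Gamma$-conjugacy class in $\mathcal R$. Thus the quotient in (3) acts on the set of these classes, and it suffices to find an infinite orbit.

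For $u\in\langle x_1,x_2\rangle$, let $\varphi_u$ be the automorphism which sends $x_n$ to $x_nu$ and fixes the other generators. Since $\langle g_1,g_2\rangle$ is infinite, there are infinitely many distinct homomorphisms $\rho\varphi_u$. They all send $x_1$ to $g_1$, so an element of $\Gamma$ conjugating one of them to another centralises $g_1$. By Lemma~\ref{L-module}(2), the centraliser of $g_1$ meets $\Lambda$ trivially, and hence is finite. So the $\rho\varphi_u$ fall into infinitely many conjugacy classes, as required.
\end{proof}

\end{document}
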